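\documentclass[a4paper,12pt,final]{amsart}
\usepackage{times,a4wide,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ran}{ran}

\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{A lower bound in Matsaev's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Matsaev conjectured that $\|P(T)\|\le\|P(S)\|$ for every polynomial
$P$ and every contraction $T$ on an $L^p$ space, $S$ being the shift
on $\ell^p$. This is true for $p=2$ and for positive contractions,
and Drury showed that it is false for $p=4$. Tensor powers of small
examples are used to prove that, whenever $1<p<\infty$ and $p\ne2$,
the best constant in the estimate $\|P(T)\|\le C\|P(S)\|$ for shifts
$T$ with $n$ nontrivial operator weights is of order $\log n$. Hence
Matsaev's inequality fails for all these $p$, whatever constant is
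allowed.
\end{abstract}

\maketitle

The question answered in this note goes back to a conjecture made by
V.~I.~Matsaev in 1966 (see \cite{Ni,Pe}): Does von Neumann's
inequality extend to contractions on $L^p$, at least up to a
constant? We prove that it does not, for any $p\ne2$ with
$1<p<\infty$. The method comes from the work of J.~Ortega-Cerd\`a and
K.~Seip \cite{OS} on Nehari's theorem, where a gap between two norms
in a two-dimensional example is made exponential by passing to tensor
powers. Our argument also determines the rate at which the constant
blows up, and the theorem is stated in this quantitative form.

Throughout, $1<p<\infty$ and $1/p+1/p'=1$, the scalars are complex,
and $\langle\cdot,\cdot\rangle$ is the bilinear pairing of $\ell^p$
with $\ell^{p'}$. Let $S$ be the shift on $\ell^p(\Z)$. Matsaev's
inequality with constant $C$ asserts that
\begin{equation}\label{mats}
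\|P(T)\|\le C\|P(S)\|
\end{equation}
for all polynomials $P$ and all contractions $T$ on an $L^p$ space.
The conjecture was that this holds with $C=1$, which for $p=2$ is von
Neumann's theorem \cite{vN}. V.~Peller \cite{Pe} and R.~Coifman,
R.~Rochberg, and G.~Weiss \cite{CRW} verified it for operators
dominated by a positive contraction, by means of isometric dilations
(cf.\ \cite{AS}). S.~Drury \cite{Dr} found a computer-assisted
counterexample for $p=4$. As far as we know, the conjecture has
remained open for general $p$, and it has not been decided for any
$p\ne2$ whether \eqref{mats} holds with a larger constant.

We will only need contractions of a special kind. Let $X$ be a
finite-dimensional $\ell^p$ space. A \emph{weighted shift} is an
operator on $\ell^p(\Z;X)$ of the form
\[ (Tx)(s)=W(s)x(s-1), \]
where the weights $W(s)$ are contractions on $X$. Since
$\ell^p(\Z;X)$ is isometric to $\ell^p$, this is a contraction on an
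$L^p$ space. Let $C_p(n)$ be the least $C$ such that \eqref{mats}
holds for all $P$ and all weighted shifts in which at most $n$
weights differ from the identity.

\begin{theorem}
If $1<p<\infty$ and $p\ne2$, then there is a positive constant $c_p$
such that $C_p(n)\ge c_p\log n$ for every $n\ge1$.
\end{theorem}

Taking a direct sum of weighted shifts, we obtain a single
contraction $T$ on $\ell^p$ for which $\|P(T)\|/\|P(S)\|$ is
unbounded as $P$ varies. The same is then true on every
infinite-dimensional $L^p$ space, because such a space contains a
contractively complemented isometric copy of $\ell^p$. In the
terminology of C.~Arhancet and C.~Le Merdy \cite{AL}, this
contraction is not $p$-polynomially bounded.

The theorem also rules out a dilation theory for general contractions
on $L^p$. The transference principle of Coifman and Weiss \cite{CW}
says that if $\pi$ is a representation of $\Z^d$ on an $L^p$ space
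and $k$ is a finitely supported function on $\Z^d$, then
\begin{equation}\label{transfer}
\Big\|\sum_g k(g)\pi(g)\Big\|\le\sup_g\|\pi(g)\|^2\,
\sup_{\|f\|_p=1}\|k*f\|_{\ell^p(\Z^d)}.
\end{equation}
It follows that our $T$ has no loose dilation in the sense of
\cite{AL}. That is, we cannot have $T^j=QU^jJ$ for all $j\ge0$ with
$J$ and $Q$ bounded and $U$ an invertible operator on an $L^p$ space
satisfying $\sup_{j\in\Z}\|U^j\|<\infty$.

The adjoint of a weighted shift becomes a weighted shift after the
reflection $s\mapsto-s$, and $P(S)$ has the same norm on $\ell^p$ as
on $\ell^{p'}$. Hence $C_p(n)=C_{p'}(n)$, and \emph{we assume from
now on that $p>2$}. We will often use that the norm of a tensor
product of operators between $\ell^p$ spaces is the product of their
norms, as follows from Fubini's theorem.

The proof rests on two lemmas. The first produces the logarithm, with
a triangular matrix in the place of $P(S)$. As in the classical
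estimate for the triangular projection \cite{KP}, it comes from the
matrix $(1/(i-j))$. The point is that a tensor power carries out the
truncation at bounded cost.

\begin{lemma}\label{one}
There is a constant $A_p$ with the following property. For every
$n\ge1$ we can find a strictly lower triangular matrix
$(a_{uv})_{u,v=1}^m$ of norm at most $A_p$ on $\ell^p_m$,
contractions $W_2,\dots,W_m$ on a finite-dimensional $\ell^p$ space
$X$, all but $n$ of which are the identity, and unit vectors
$x_v\in X$ and $y_u\in X^*$ such that
\begin{equation}\label{gain}
\frac1m\sum_{v<u}a_{uv}\langle W_u\cdots W_{v+1}x_v,y_u\rangle
\ge\log n-1.
\end{equation}
\end{lemma}

\begin{proof}
Our two-dimensional example is
\[ H=2^{-1/p'}\begin{pmatrix}1&1\\1&-1\end{pmatrix}. \]
It is a contraction on $\ell^p_2$, since
$\|Hx\|_p\le\|Hx\|_2=2^{1/p-1/2}\|x\|_2\le\|x\|_p$. On the other
hand, $H^2=\rho I$ with $\rho=2^{2/p-1}<1$. The columns of $H$ have
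norm $\rho$ as well.

Let $X=\ell^p(\{0,1\}^n)$ be the $n$-th tensor power of $\ell^p_2$,
and let $H_s$ be $H$ acting on the $s$-th factor. The $H_s$ are
commuting symmetric matrices. For $0\le i,j\le n$ we set
\[ U_i=H_{i+1}\cdots H_n,\qquad V_j=H_1\cdots H_j. \]
The block matrix with entries $U_iV_j/(i-j)$ for $i\ne j$ and zeros
on the diagonal is obtained from the discrete Hilbert transform by
multiplying on each side by a block diagonal contraction. By
M.~Riesz's theorem, its norm on $\ell^p(\{0,\dots,n\};X)$ is bounded
independently of $n$. When $i<j$, each of $H_{i+1},\dots,H_j$ occurs
twice in $U_iV_j$, so that
\[ \|U_iV_j\|\le\rho^{j-i}. \]
Hence the part above the diagonal has norm at most
$\sum_{d\ge1}\rho^d/d$. We conclude that the part below the diagonal
has norm at most a constant $A_p$.

We take this lower part as $(a_{uv})$. Thus $m=(n+1)2^n$, the indices
are the pairs $u=(i,\beta)$ and $v=(j,\alpha)$ with
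$\alpha,\beta\in\{0,1\}^n$, listed in lexicographic order, and
\[ a_{uv}=\frac{(U_iV_j)_{\beta\alpha}}{i-j}\quad\text{if }i>j,
\qquad a_{uv}=0\quad\text{otherwise}. \]
For $1\le i\le n$, let $W_u=H_i$ when $u$ is the first index of the
form $(i,\beta)$, and let all other $W_u$ be the identity. Then
$W_u\cdots W_{v+1}=H_{j+1}\cdots H_i$ when $i>j$. Writing $e_\alpha$
for the standard basis vectors, we choose the unit vectors
\[ x_v=\rho^{-n}H_1\cdots H_ne_\alpha,\qquad y_u=e_\beta. \]
Since $U_iV_j$ is symmetric, we have for $i>j$
\[ \sum_\alpha(U_iV_j)_{\beta\alpha}H_{j+1}\cdots H_i\,x_{(j,\alpha)}
=\rho^{-n}H_{j+1}\cdots H_i\,(H_1\cdots H_n)\,U_iV_je_\beta
=e_\beta, \]
because each $H_s$ occurs exactly twice in the last product. The
left-hand side of \eqref{gain} is therefore
\[ \frac1{n+1}\sum_{0\le j<i\le n}\frac1{i-j}
=\sum_{d=1}^n\frac1d-\frac n{n+1}\ge\log n-1. \qedhere \]
\end{proof}

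To turn $(a_{uv})$ into a scalar polynomial, we need convolution
operators that behave like matrix units. The second lemma supplies
them. Its building blocks are the quadratic phases familiar from the
construction of mutually unbiased bases \cite{WF}. We write $\Z_r$
for the integers modulo $r$.

\begin{lemma}\label{two}
Let $m\ge1$ and $\varepsilon>0$. Then there exist a group
$\Gamma=\Z_r^\nu$, convolution operators $R_1,\dots,R_m$ and
$L_1,\dots,L_m$ on $\ell^p(\Gamma)$, and unit vectors
$\varphi_v\in\ell^p(\Gamma)$ and $\psi_u\in\ell^{p'}(\Gamma)$ such
that
\begin{equation}\label{rowcol}
\Big\|\sum_uR_uf_u\Big\|_p\le(1+\varepsilon)
\Big(\sum_u\|f_u\|_p^p\Big)^{1/p},\qquad
\Big(\sum_v\|L_vf\|_p^p\Big)^{1/p}\le(1+\varepsilon)\|f\|_p
\end{equation}
for all $f_1,\dots,f_m$ and $f$, and such that
\begin{equation}\label{units}
\big|\langle R_{u'}L_{v'}\varphi_v,\psi_u\rangle
-\delta_{uu'}\delta_{vv'}\big|\le\varepsilon
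\end{equation}
for all $u,u',v,v'$.
\end{lemma}

\begin{proof}
Let $r$ be an odd prime and $\M$ the additive group of symmetric
$2\times2$ matrices over $\Z_r$. For $E\in\M$, consider the function
\[ x\mapsto r^{-2}\sum_{\xi\in\Z_r^2}
\exp\big(2\pi i(\xi\cdot E\xi+x\cdot\xi)/r\big) \]
on $\Z_r^2$. Squaring the Gauss sum, we see that its modulus is
$r^{-(\rk E)/2}$ on the range of $E$ and zero elsewhere. Let
$\kappa_E$ be its $N$-th tensor power, a function on
$G=(\Z_r^2)^N$, and put $q=r^N$. Then $\kappa_E$ has modulus
$q^{-(\rk E)/2}$ on $(\ran E)^N$ and vanishes elsewhere. Moreover,
convolution with $\kappa_E$ is unitary on $\ell^2(G)$, and
$\kappa_E*\kappa_{A}=\kappa_{E+A}$. With $\gamma=1/2-1/p>0$, we set
\[ K_Ef=q^{-\gamma\rk E}\,\kappa_E*f,\qquad
h_E=q^{\gamma\rk E}\,\kappa_E. \]
The $h_E$ are unit vectors in $\ell^p(G)$, $h_0$ is the point mass at
$0$, and
\begin{equation}\label{action}
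K_Eh_A=q^{\gamma(\rk A-\rk E-\rk(A+E))}\,h_{A+E}.
\end{equation}
Below, $o(1)$ stands for a quantity that tends to zero when
$N\to\infty$ with $r$ fixed, uniformly in the functions involved.

We begin by showing that, for every nonzero subspace $\Lambda$ of
$\Z_r^2$,
\begin{equation}\label{column}
\sum_{\ran E=\Lambda}\|K_Ef\|_p^p\le(1+o(1))\|f\|_p^p.
\end{equation}
These operators act separately on the cosets of $\Lambda^N$, so we
may assume that $f$ is supported on one coset and that $\|f\|_p=1$.
By H\"older's inequality, $g=q^{-\gamma\dim\Lambda}f$ satisfies
$\|g\|_2\le1$. For each $E$, the values $K_Ef(x)=\kappa_E*g(x)$ are
the coefficients of $g$ in an orthonormal basis of $\ell^2$ of the
coset. There are at most $r^3$ such bases. The inner product of
vectors from the bases belonging to $E\ne E'$ is a value of
$\kappa_{E-E'}$, and so its modulus is at most $q^{-1/2}$. The
coefficients of modulus at most $t$ contribute at most $r^3t^{p-2}$
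to the left-hand side of \eqref{column}. The remaining ones number at
most $r^3t^{-2}$, so the Gram matrix of the corresponding vectors has
norm at most $1+r^3t^{-2}q^{-1/2}$. This number bounds the sum of the
squared moduli of those coefficients. It also bounds the sum of their
$p$-th powers, since no modulus exceeds $1$. Choosing $t=q^{-1/8}$,
we get \eqref{column}.

Next we claim that if $Y\subset G$ has at most $b$ points, with $b$
independent of $N$, then
\begin{equation}\label{sparse}
\sum_{\rk E=1}\|1_YK_Ef\|_p^p\le(1+o(1))\|f\|_p^p
\end{equation}
uniformly in $Y$. If $\ran E$ is the line $\Lambda$, then $1_YK_Ef$
depends only on the restriction of $f$ to $Y+\Lambda^N$. There are
$r+1$ lines, and cosets of $\Lambda^N$ for two different lines have
at most one point in common. Hence the set $Z$ of points that belong
to more than one of the sets $Y+\Lambda^N$ has at most $(r+1)^2b^2$
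elements. By \eqref{action}, $K_E$ maps a point mass to a function of
norm $q^{-2\gamma}$, and therefore $\|K_E(1_Zf)\|_p=o(1)\|f\|_p$. We
now obtain \eqref{sparse} by applying \eqref{column} to the
restrictions of $f$ to the disjoint sets
$(Y+\Lambda^N)\setminus Z$.

For $j=1,2$, let $\sigma_j$ be the number of matrices of rank $j$ in
$\M$ and $\mu_j$ the number of subspaces of dimension $j$ in
$\Z_r^2$. Thus
\[ \sigma_1=r^2-1,\qquad\sigma_2=r^3-r^2,\qquad
\mu_1=r+1,\qquad\mu_2=1. \]
Writing $f(A)$ for $f(A,\cdot)$, we define two convolution operators
on the group $\M\times G$ by
\[ (F_jf)(A)=\sigma_j^{-1/p'}\mu_j^{-1/p}
\sum_{\rk E=j}K_Ef(A-E),\qquad j=1,2. \]
For every $Y\subset G$, H\"older's inequality gives
\[ \|1_{\M\times Y}F_jf\|_p^p\le\frac1{\mu_j}\sum_{A\in\M}\,
\sum_{\rk E=j}\|1_YK_Ef(A)\|_p^p. \]
Taking $Y=G$ and using \eqref{column}, we find that
$\|F_j\|\le1+o(1)$. If instead $Y$ has at most $b$ points, then
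\eqref{sparse} yields
\begin{equation}\label{small}
\|1_{\M\times Y}F_1f\|_p^p\le\frac{1+o(1)}{r+1}\,\|f\|_p^p.
\end{equation}

The two operators nearly attain their norms at the same vector. Let
$\omega(A)=\sigma_2^{-1/p}h_A$ when $\rk A=2$, and $\omega(A)=0$
otherwise, so that $\|\omega\|_p=1$. By \eqref{action},
$(F_2\omega)(0)=h_0$. If $A$ and $E$ have rank one, then $A-E$ has
rank two exactly when their ranges differ, which for a given $A$
happens for $r^2-r$ matrices $E$. Hence \eqref{action} shows that
\[ (F_1\omega)(A)=\sigma_1^{-1/p'}\mu_1^{-1/p}\sigma_2^{-1/p}
(r^2-r)\,h_A\qquad\text{when }\rk A=1. \]
Summing over the $\sigma_1$ matrices of rank one, we arrive at
\begin{equation}\label{common}
\|F_1\omega\|_p^p\ge\frac{r-1}r\Big(\frac r{r+1}\Big)^{p-1},
\qquad\|F_2\omega\|_p\ge1.
\end{equation}

The images of $F_1$ and $F_2$, on the other hand, are almost
disjointly supported. Suppose that $\|f_1\|_p^p+\|f_2\|_p^p\le1$.
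When $\rk E=2$, the norm of $K_E$ on $\ell^2$ is $q^{-2\gamma}$,
while $\|f_2\|_2\le(r^3q^2)^\gamma$. It follows that
$\|F_2f_2\|_2\le B$ for a constant $B$ independent of $N$. Choose $t$
so that $B^2t^{p-2}=1/r$, and let $Y$ be the projection onto $G$ of
the set where $|F_2f_2|>t$. Then $Y$ has at most $B^2t^{-2}$ points.
The restriction of $F_2f_2$ to the complement of $\M\times Y$ has
norm at most $r^{-1/p}$, and the restriction of $F_1f_1$ to
$\M\times Y$ is estimated by \eqref{small}. The remaining parts of
these two functions have disjoint supports, whence
\begin{equation}\label{row}
\|F_1f_1+F_2f_2\|_p\le1+2r^{-1/p}+o(1).
\end{equation}

We now pass to tensor powers once more. Fix $k$ with $2^k\ge m$, and
let $R_1,\dots,R_m$ be the operators
$F_{j_1}\otimes\cdots\otimes F_{j_k}$ on $\ell^p((\M\times G)^k)$
corresponding to $m$ distinct words in $\{1,2\}^k$. The map
$(f_u)\mapsto\sum R_uf_u$ is a restriction of the $k$-th tensor power
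of the map $(f_1,f_2)\mapsto F_1f_1+F_2f_2$. Put
$\Omega=\omega^{\otimes k}$ and let $\eta>0$. By \eqref{common} and
\eqref{row}, if we take first $r$ and then $N$ large enough, then
this map has norm at most $1+\eta$, and $\|R_u\Omega\|_p\ge1-\eta$
for every $u$. Let $\theta_u$ be a unit vector in $\ell^{p'}$ with
$\langle R_u\Omega,\theta_u\rangle=\|R_u\Omega\|_p$. Testing the map
on multiples of $\Omega$, we get
\[ \sum_{u'}|\langle R_{u'}\Omega,\theta_u\rangle|^{p'}
\le(1+\eta)^{p'}. \]
Consequently, $\langle R_{u'}\Omega,\theta_u\rangle$ is as close to
$\delta_{uu'}$ as we please when $\eta$ is small.

We may also assume that $\sigma_2\ge m$. Choose distinct matrices
$E_1,\dots,E_m$ of rank two and set $L_v=K_{E_v}$. By \eqref{action},
$\langle L_{v'}h_{-E_v},h_0\rangle=\delta_{vv'}+o(1)$. Finally, let
$\Gamma=(\M\times G)^k\times G$, let $R_u$ act on the first factor
and $L_v$ on the second, and set
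\[ \varphi_v=\Omega\otimes h_{-E_v},\qquad
\psi_u=\theta_u\otimes h_0. \]
For small $\eta$ and large $N$, we then have \eqref{units} and the
first inequality in \eqref{rowcol}. The second inequality in
\eqref{rowcol} follows from \eqref{column} with $\Lambda=\Z_r^2$.
\end{proof}

\begin{proof}[Proof of the theorem]
Fix $n$ and take $m$, $a_{uv}$, $W_u$, $x_v$, $y_u$ from
Lemma~\ref{one}. Let $\varepsilon>0$ and apply Lemma~\ref{two}. For
$1\le d<m$, let $k_d$ be the kernel on $\Gamma=\Z_r^\nu$ of the
convolution operator
\[ \sum_{u-v=d}a_{uv}R_uL_v. \]
Convolution on $\Z\times\Gamma$ with $(d,g)\mapsto k_d(g)$ is the
operator
\[ \mathcal K=\sum_{u,v}a_{uv}(S^u\otimes R_u)(S^{-v}\otimes L_v). \]
It is the composition of a column, the matrix $(a_{uv})$, and a row,
so \eqref{rowcol} gives $\|\mathcal K\|\le(1+\varepsilon)^2A_p$.

We lift $\mathcal K$ to $\Z\times\Z^\nu$ by means of a triangular
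weight, a standard device for extending multipliers (cf.\ \cite{Jo}).
Functions on $\Gamma$ will be viewed as periodic functions on
$\Z^\nu$. Set
\[ w(g)=\prod_{i=1}^\nu\max(1-|g_i|/r,\,0),\qquad g\in\Z^\nu, \]
and note that $w$ sums to $1$ over each residue class modulo $r$.
There are $r^\nu$ translates of the standard tiling of $\Z^\nu$ by
cubes of side $r$. For each of them, we identify every cube with
$\Gamma$ and form the direct sum of the resulting copies of
$\mathcal K$. The proportion of tilings in which $g$ and $g'$ lie in
the same cube is $w(g-g')$. Hence the average of these direct sums is
convolution with $(d,g)\mapsto w(g)k_d(g)$, and this convolution has
norm at most $\|\mathcal K\|$.

Let $M$ be a positive multiple of $r$, and consider the cubes
\[ I=[0,M)^\nu\cap\Z^\nu,\qquad J=[-r,M+r)^\nu\cap\Z^\nu. \]
The homomorphism $\lambda(g)=\sum_ig_i(M+2r)^{i-1}$ is injective on
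$J$. Choose an even integer $D$ such that $|\lambda|<D/2$ on $J$. Our
polynomial is
\[ P(z)=\sum_{d=1}^{m-1}\sum_{g\in\Z^\nu}
w(g)k_d(g)\,z^{dD+\lambda(g)}; \]
the exponents are positive because $w$ is supported on $J$. Applying
\eqref{transfer} with $\pi(d,g)=S^{dD+\lambda(g)}$, we get
\begin{equation}\label{upper}
\|P(S)\|\le(1+\varepsilon)^2A_p.
\end{equation}

Let $T$ be the weighted shift with $W(uD-D/2)=W_u$ for $2\le u\le m$
and all other weights equal to the identity. Only $n$ of its weights
differ from the identity. We test $P(T)$ on the sequences $x$ and $y$
given by
\[ x(vD+\lambda(g))=\varphi_v(g)x_v\quad(g\in J),\qquad
y(uD+\lambda(g))=\psi_u(g)y_u\quad(g\in I) \]
for $1\le u,v\le m$, and equal to zero elsewhere. Their norms satisfy
\[ \|x\|_p^p=m(M/r+2)^\nu,\qquad\|y\|_{p'}^{p'}=m(M/r)^\nu. \]
If $g\in I$ and $w(g')\ne0$, then $g-g'\in J$, and the product of the
weights met on the way from $vD+\lambda(g-g')$ to $uD+\lambda(g)$ is
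$W_u\cdots W_{v+1}$. Since $w$ sums to $1$ over each residue class,
it follows that
\[ (P(T)x)(uD+\lambda(g))
=\sum_{v<u}(k_{u-v}*\varphi_v)(g)\,W_u\cdots W_{v+1}x_v,
\qquad g\in I, \]
where the convolution is taken on $\Gamma$. Therefore
\[ \frac{\langle P(T)x,y\rangle}{\|x\|_p\|y\|_{p'}}
=\Big(\frac M{M+2r}\Big)^{\nu/p}\frac1m\sum_{v<u}
\langle k_{u-v}*\varphi_v,\psi_u\rangle
\langle W_u\cdots W_{v+1}x_v,y_u\rangle. \]
By \eqref{units}, $\langle k_{u-v}*\varphi_v,\psi_u\rangle$ differs
from $a_{uv}$ by at most $\varepsilon\sum_{u',v'}|a_{u'v'}|$. We let
first $M\to\infty$ and then $\varepsilon\to0$. In view of
\eqref{gain} and \eqref{upper}, the result is
\[ C_p(n)\ge(\log n-1)/A_p. \]
Since also $C_p(n)\ge1$, the theorem follows.
\end{proof}

The logarithm in the theorem is the true order of growth. Indeed, the
$n$ exceptional weights divide $\Z$ into at most $n+1$ intervals, and
each block of $P(T)$ with respect to this partition is the
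corresponding block of $P(S)$ tensored with the product of the
intervening weights. The block diagonal part thus has norm at most
$\|P(S)\|$. If we split the family of intervals into two halves, then
the corner of $P(T)$ that maps the first half to the second is a
corner of $P(S)\otimes I$ multiplied on each side by a block diagonal
contraction. Splitting each half again and continuing in this way, we
obtain
\[ C_p(n)\le1+\lceil\log_2(n+1)\rceil. \]

\end{document}
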